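\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Jap}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Convergence to Equilibrium for the Inhomogeneous Landau-Fermi-Dirac Equation}
\author{Claude}
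\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth, rapidly decaying solution of the spatially inhomogeneous Landau-Fermi-Dirac equation with Coulomb potential on the torus converges, at an algebraic rate, to the equilibrium with the same mass, momentum and energy. We assume no smallness, no symmetry and no estimate that is uniform in time. The result applies to the large-data global solutions recently constructed by Golding and Henderson. The same proof shows that every bounded solution of the classical inhomogeneous Landau-Coulomb equation converges to its Maxwellian.
\end{abstract}

\maketitle

\section{Introduction}

We study the large time behavior of the Landau-Fermi-Dirac equation
\begin{equation}\label{eq:LFD}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot J,\qquad
J(v)=\int_{\R^3}a(v-w)\big[g(w)\nabla f(v)-g(v)\nabla f(w)\big]\dd w,
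\end{equation}
for $f=f(t,x,v)$ with $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. Here
\[
g=f(1-f),\qquad a(z)=\frac1{8\pi|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big).
\]
The equation describes Coulomb collisions between fermions, and it preserves the Pauli bound $0\le f\le1$. The choice $g=f$ gives the classical \emph{Landau-Coulomb equation}.

We call a solution \emph{regular} if it is smooth for $t>0$, satisfies $0<f<1$ there, and decays with all its derivatives faster than any power of $|v|$, locally uniformly in $t>0$. Such solutions exist for large data. Suppose that $0\le f_{\rm in}\le1$, that $\Jap v^mf_{\rm in}$ is bounded for every $m$, and that $f_{\rm in}$ stays away from $0$ and $1$ on some ball of phase space. Golding and Henderson \cite{GH} proved that \eqref{eq:LFD} then has a global regular solution which attains $f_{\rm in}$ in $L^1$.

The equilibria of \eqref{eq:LFD} are the functions
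\begin{equation}\label{eq:Mp}
M_p=\frac1{1+e^{-\eta_p}},\qquad \eta_p(v)=\alpha+u\cdot v-\frac\beta2|v|^2,\qquad p=(\alpha,u,\beta),\quad\beta>0 .
\end{equation}
A regular solution conserves mass, momentum and energy. Since $0<f<1$, exactly one equilibrium $M$ has the same values of these quantities \cite{Lu}. The relative entropy
\[
\cH(t)=\iint_{\T^3\times\R^3}f\log\frac fM+(1-f)\log\frac{1-f}{1-M}\dd v\dd x
\]
is non-increasing. The estimates of \cite{GH} grow exponentially in time, and that paper leaves open whether the solutions converge to $M$. We prove that they do.

\begin{thm}\label{thm:main}
Let $f$ be any regular solution of \eqref{eq:LFD}, and let $\kappa=10^{-3}$. There is a constant $C$, depending on $f$, such that for all $t\ge1$
\[
\cH(t)\le Ct^{-\kappa/4}\qquad\text{and}\qquad
\iint_{\T^3\times\R^3}|f(t)-M|\,\Jap v^{2+\kappa/2}\dd v\dd x\le Ct^{-\kappa^2/40}.
\]
\end{thm}

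In particular, no energy escapes to infinite velocities, and the local mass, momentum and energy densities converge to constants in $L^1(\T^3)$. To our knowledge, this is the first unconditional result of this kind for a spatially inhomogeneous Landau equation with arbitrary data in three space dimensions.

Global regularity is open for the classical equation. There we show that convergence follows from an upper bound on $f$ alone. In the following statement, regularity is defined as above with $f>0$ in place of $0<f<1$.

\begin{thm}\label{thm:classical}
Let $f$ be a regular solution of the Landau-Coulomb equation on $\T^3\times\R^3$ with $\sup_{t,x,v}f<\infty$. Let $M$ be the Maxwellian with the same mass, momentum and energy, and put $\cH=\iint f\log(f/M)$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{thm}

We have not optimized $\kappa$, and we expect the true decay to be faster than any power of $t$. The constant $C$ is not explicit, because part of the proof uses compactness. We do not prove that $\sup_x\int f\dd v$ stays bounded as $t\to\infty$. The proof is arranged so that no such bound is needed.

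\subsection{History and Review of the Problem}

For space-homogeneous solutions, regularity and relaxation are now well understood. Guillen and Silvestre \cite{GS} ruled out blow-up for the Landau-Coulomb equation through the monotonicity of the Fisher information, and Bowman and Ji \cite{BJ} did the same for the isotropic model of Krieger and Strain. Rates of convergence to the Maxwellian were obtained in \cite{CDH}. The homogeneous version of \eqref{eq:LFD} was treated in \cite{GGZ}.

For inhomogeneous solutions, convergence is known near equilibrium \cite{Guo,CM}. Far from equilibrium, the basic result is that of Desvillettes and Villani \cite{DV}. They obtain decay faster than any power of $t$, assuming that all moments and derivatives are bounded and that $f$ has a positive lower bound, uniformly in time. These hypotheses have not been verified for general data. Compactness arguments, as in \cite{D90}, show under much weaker hypotheses that limit points are equilibria. They give no rate, and they do not identify the temperature of the limit, because a vanishing amount of mass may carry energy to infinity.

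Global weak solutions of \eqref{eq:LFD} were constructed by Sampaio \cite{Sam}. The smooth solutions of \cite{GH} rest on a barrier argument, related to \cite{GHS}, which shows that the velocity tails grow at most exponentially. The Pauli bound by itself is not expected to control the tails: for very hard potentials, solutions of the Landau equation can implode while $f$ stays bounded \cite{Bed}.

\subsection{Outline of Paper and Main Ideas}

Split the gas into a slow \emph{bulk} and \emph{fast} particles. A particle of speed $R\gg1$ gives its energy to the bulk in a time of order $R^3$. Collisions between fast particles can send energy to still higher speeds, and the Pauli bound allows this to happen in a time of order one. The total mass at speed $R$ is $O(R^{-2})$, so such collisions matter only if the fast particles are strongly concentrated in space. The heart of the proof is that they cannot stay concentrated for long enough.

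This is shown in Section \ref{sec:core}, by separating spatial scales. Concentration at fine scales is excluded by an averaging lemma, combined with the smoothness in $v$ that the bulk gives to fast particles. At coarse scales we follow straight lines forward in time. Only a small fraction of the directions issuing from a point can meet much concentration later on. The other directions are handled by a corrector. If the colliding particles favor the exceptional directions, then their distribution is far from isotropic, and their collisions are paid for by entropy dissipation.

Two degeneracies must be handled along the way. First, the bulk may be absent from part of the torus. In Section \ref{sec:bulk} we bound the space-time measure of this set, and the loss it causes is just small enough to be absorbed. Second, the diffusion vanishes where $f$ takes only the values $0$ and $1$. Lemma \ref{lem:BV} extracts from the entropy dissipation an estimate of $BV$ type which does not degenerate there.

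Section \ref{sec:prelim} contains the basic tools, and Section \ref{sec:static} studies states with small dissipation. Section \ref{sec:fast} contains the moment and entropy estimates for fast particles. The theorems are proved in Section \ref{sec:end}.

Several ingredients are adapted from earlier work. Lemma \ref{lem:avg} uses the commutator method for averaging lemmas \cite{JLT,AL}. Lemma \ref{lem:desv} is a variant of the entropy dissipation estimates of Desvillettes \cite{D15}; see \cite{ABDL} for the Fermi-Dirac case. Proposition \ref{prop:weak} follows the classical compactness approach \cite{D90}. Integrating an interaction along nearly straight trajectories is an idea from the theory of the Vlasov-Poisson system \cite{Pf,Sch}.

\section{Preliminary Set-up}\label{sec:prelim}

We write $z=v-w$ and $\nabla=\nabla_v$, and a star denotes evaluation at $w$. A bar denotes the average over $\T^3$. Constants implicit in $\lesssim$ may depend on the solution and on $\kappa$, but not on the parameters $T,L,R,r,K,\delta$ introduced below. We use
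\[
a[e]:=e\cdot a(z)e=\frac{|z\times e|^2}{8\pi|z|^3},\qquad a(z)z=0,\qquad \dv a=-\frac z{4\pi|z|^3},\qquad|\nabla^ja|\lesssim|z|^{-1-j}.
\]
Set
\[
s(f)=f\log f+(1-f)\log(1-f),\qquad \eta=s'(f),\qquad\xi=\nabla\eta=\frac{\nabla f}g,\qquad U=\int\frac{f_*}{|z|}\dd w .
\]
Then $J=\int gg_*\,a(\xi-\xi_*)\dd w$, and the $H$-theorem reads
\begin{equation}\label{eq:H}
\cH'(t)=\frac{\mathrm d}{\mathrm dt}\iint s(f)=-\int_{\T^3}D\dd x,\qquad D=D(f)=\frac12\iint gg_*\,a[\xi-\xi_*]\dd w\dd v .
\end{equation}
In particular $\int_1^\infty\!\int D\dd x\dd t<\infty$.

A non-negative function with bounded second derivatives satisfies $|\nabla f|^2\lesssim f$. Applying this locally to $f$ and $1-f$ shows that $g|\xi|^2$ is bounded and rapidly decaying for a regular solution, locally in $t>0$. This justifies the computations below. By comparing $f$ with $e^{-|v|^{\kappa/2}}$ we also get
\begin{equation}\label{eq:logs}
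|s(f)|+g|\eta|+g\eta^2\lesssim f|v|^\kappa+e^{-|v|^{\kappa/2}/2}\qquad\text{for }|v|\ge1 .
\end{equation}

For a Lipschitz weight $\chi(v)$, define
\[
d_\chi(v)=\int gg_*\,a[\chi\xi-\chi_*\xi_*]\dd w,
\]
so that $\int d_1\dd v=2D$. We have
\[
\chi J=\int gg_*\,a(\chi\xi-\chi_*\xi_*)\dd w+g\int(\chi_*-\chi)\,a\nabla f_*\dd w .
\]
The Cauchy-Schwarz inequality in the first term and an integration by parts in the second give
\begin{equation}\label{eq:flux}
|\chi J|\lesssim\sqrt{d_\chi\,gU}+\|\nabla\chi\|_\infty\,gU .
\end{equation}

The first lemma controls the derivatives of $f$ along the spheres around a well chosen center. It requires no lower bound on $g$.

\begin{lem}\label{lem:BV}
Let $f:\R^3\to(0,1)$ be smooth and let $b$ be a ball of radius $r$. Let $\psi,\psi'\ge0$ be smooth, nonzero and supported in $b$, and let $\chi>0$ on $b$. Assume that $\psi,\psi',\chi,\chi^{-1}\le C_0$ and $|\nabla\psi|,|\nabla\psi'|,|\nabla\chi|\le C_0/r$ on $b$. If $\int\psi g\le\int\psi'g$, then there is $w\in\supp\psi'$ such that
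\[
\Big(\int\psi\,|(v-w)\times\nabla f|\dd v\Big)^2\le C(C_0)\Big[r^3\iint_{b\times b}gg_*\,a[\chi\xi-\chi_*\xi_*]+\Big(\int_bf\Big)^2\Big].
\]
\end{lem}

\begin{proof}
Call $\Theta$ the expression in brackets. On $b\times b$ we have
\[
Cr^3a[\chi\xi-\chi_*\xi_*]\ge\chi^2|z\times\xi|^2-2\chi\chi_*(z\times\xi)\cdot(z\times\xi_*).
\]
Multiply by $\psi\psi'_*gg_*$ and integrate. The last term becomes
\[
-2\iint\psi\chi\,\psi'_*\chi_*\,(z\times\nabla f)\cdot(z\times\nabla f_*),
\]
which is $O((\int_bf)^2)$ after one integration by parts in $v$ and one in $w$. Hence
\[
\int\psi'_*g_*\int\psi\,\frac{|z\times\nabla f|^2}g\dd v\dd w\lesssim\Theta .
\]
Let $\Phi(w)=\int\psi|z\times\nabla f|\dd v$. By Cauchy-Schwarz, $\int\psi'_*g_*\Phi^2\dd w\lesssim\Theta\int\psi g\le\Theta\int\psi'g$. So $\Phi(w)^2\lesssim\Theta$ for some $w\in\supp\psi'$.
\end{proof}

The second lemma is an averaging estimate that accepts a flux in $L^1$. Let $\hat F(k,\omega)$ denote the Fourier transform in $(x,v)$, with $k\in2\pi\mathbb Z^3$, and put
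\[
\|F\|_{K,r}^2=\sum_k\int\frac{|k|^2}{K^2+|k|^2}\,\frac{|\hat F|^2}{\Jap{r\omega}^3}\dd\omega .
\]
Note that $\|F\|_{1,1}$ is comparable to $\|F-\bar F\|_{L^2_xH^{-3/2}_v}$. Let $\Pi_\delta$ be the projection onto $\{|\omega|\ge1/\delta\}$.

\begin{lem}\label{lem:avg}
Let $K\ge1$ and $0<\delta\le r$. There is a convolution operator $\cM$, vanishing on functions independent of $x$, such that
\begin{equation}\label{eq:Mbounds}
\|\cM\|_{L^q\to L^q}\lesssim\frac{\log(2r/\delta)}{Kr},\qquad\|\nabla\cM\|_{L^q\to L^q}\lesssim\frac1{Kr\delta}\qquad(1\le q\le\infty),
\end{equation}
and with the following property. If $f$ solves \eqref{eq:LFD} on a compact time interval $I$, $\psi\in C_c^\infty(\R^3_v)$ and $F=\psi f$, then
\[
\int_I\|F\|_{K,r}^2\lesssim\frac\delta r\int_I\|\Pi_\delta(F-\bar F)\|_{L^2}^2+\frac1{Kr}\sup_I\|F\|_{L^2}^2+\int_I\iint|J|\,|\nabla(\psi\cM F)| .
\]
\end{lem}

\begin{proof}
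Let $\zeta$ be a smooth function with $\one_{B_1}\le\zeta\le\one_{B_2}$, even in its argument. Let $\cM$ have the real, even symbol
\[
\mathfrak m(k,\omega)=\frac k{K^2+|k|^2}\cdot\frac{\omega}{\Jap{r\omega}}\,\zeta(\delta\omega).
\]
Up to a constant, the kernel of the first factor is the periodization of $\nabla_x(e^{-K|x|}/|x|)$, whose $L^1$ norm is $O(1/K)$. Split the second factor into the piece $|\omega|\lesssim1/r$ and dyadic pieces $|\omega|\sim\lambda\in[1/r,2/\delta]$. Each piece has a kernel of $L^1$ norm $O(1/r)$, and the gradient of this kernel has norm $O(\lambda/r)$. This proves \eqref{eq:Mbounds}.

The operator $v\cdot\nabla_x$ acts on $\hat F$ as $-k\cdot\nabla_\omega$. Therefore, up to the constant in Plancherel's theorem,
\[
\frac{\mathrm d}{\mathrm dt}\langle\cM F,F\rangle=-\sum_k\int(k\cdot\nabla_\omega\mathfrak m)|\hat F|^2\dd\omega-2\iint J\cdot\nabla(\psi\cM F).
\]
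Since $k\cdot\nabla_\omega(k\cdot\omega/\Jap{r\omega})\ge|k|^2\Jap{r\omega}^{-3}$, we have
\[
k\cdot\nabla_\omega\mathfrak m\ge\frac{|k|^2}{K^2+|k|^2}\Big(\frac1{\Jap{r\omega}^3}-C\frac\delta r\one_{|\omega|\ge1/\delta}\Big).
\]
Integrate in time and use $|\mathfrak m|\le1/(Kr)$.
\end{proof}

\section{States with Small Entropy Dissipation}\label{sec:static}

In this section $f$ denotes a smooth function from $\R^3$ to $(0,1)$ with $D(f)<\infty$. We allow any $p\in\R^5$ in \eqref{eq:Mp}.

Suppose that $\int_{B_\Lambda}g\ge\mu>0$. The set where a polynomial is small compared with its coefficients has small measure, and $g\le1$. Hence every vector-valued polynomial $P$ of degree at most two satisfies
\begin{equation}\label{eq:poly}
\int_{B_\Lambda}g|P|^2\ge c(\mu,\Lambda)\|P\|^2,
\end{equation}
where $\|P\|$ is the size of its coefficients. The same holds for the weight $gg_*$ on $B_\Lambda\times B_\Lambda$.

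\begin{lem}\label{lem:desv}
If $\int_{B_\Lambda}g\ge\mu$, there are $u\in\R^3$ and $\beta\in\R$ such that
\[
\int g\Jap v^{-6}|\xi-u+\beta v|^2\dd v\le C(\mu,\Lambda)D(f).
\]
\end{lem}

\begin{proof}
Let $q=z\times(\xi-\xi_*)$. By \eqref{eq:poly} there are affine functions $\ell_1,\ell_2,\ell_3$ with bounded coefficients such that $\int_{B_\Lambda}g_*\ell_j(w)\dd w=0$ and $\int_{B_\Lambda}g_*\ell_j(w)w\dd w=e_j$. Then $\int_{B_\Lambda}g_*\ell_jq\dd w$ equals $-e_j\times\xi$ plus an affine function of $v$. Since $2\xi=\sum_j(e_j\times\xi)\times e_j$, there are a vector $u$ and a matrix $S$ with $|\xi-u-Sv|^2\lesssim\int_{B_\Lambda}g_*|q|^2\dd w$. As $|z|\lesssim\Jap v$ for $w\in B_\Lambda$,
\[
\int g\Jap v^{-3}|\xi-u-Sv|^2\dd v\lesssim D .
\]
It follows that $\iint_{B_\Lambda\times B_\Lambda}gg_*|z\times Sz|^2\lesssim D$. The polynomial $z\times Sz$ vanishes identically only for scalar $S$. So \eqref{eq:poly} gives $|S+\beta\,\mathrm{Id}|^2\lesssim D$ for some $\beta$, and the lemma follows.
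\end{proof}

\begin{lem}\label{lem:compact}
Suppose that $f_n\rightharpoonup f_\infty$ weakly-$*$ in $L^\infty(\R^3)$ and $D(f_n)\to0$. Then $f_n\to f_\infty$ in $L^2_{\rm loc}$. If $f_\infty(1-f_\infty)\not\equiv0$, then $f_\infty=M_p$ for some $p=(\alpha,u,\beta)$, and the parameters $(u_n,\beta_n)$ of Lemma \ref{lem:desv} converge to $(u,\beta)$.
\end{lem}

\begin{proof}
Along a subsequence, $f_n^2\rightharpoonup f_\infty^2+\nu$ with $0\le\nu\le1$. Suppose that $\nu\not\equiv0$. Choose three non-collinear points in its essential support, and bump functions $\psi_1,\psi_2,\psi_3$ around them such that no line meets all three supports. After relabeling and passing to a subsequence, $\int\psi_1g_n\le\int\psi_jg_n$ for $j=2,3$. Lemma \ref{lem:BV} with $\chi=1$ gives $w_n^j\in\supp\psi_j$ with $\int\psi_1|(v-w_n^j)\times\nabla f_n|\le C$. The vectors $v-w_n^2$ and $v-w_n^3$ are uniformly non-parallel on $\supp\psi_1$, so $\int\psi_1|\nabla f_n|\le C$. Thus $f_n$ converges strongly near the first point, which is a contradiction.

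If $g_\infty\not\equiv0$, then Lemma \ref{lem:desv} applies on a fixed ball $B_\Lambda$ for large $n$. It gives
\[
\nabla f_n-g_n(u_n-\beta_nv)\to0\quad\text{in }L^2_{\rm loc}.
\]
Test this against $\psi(v)(u_n-\beta_nv)$, where $\psi$ is a cutoff equal to $1$ on $B_\Lambda$. By \eqref{eq:poly}, $(u_n,\beta_n)$ is bounded. Every limit point satisfies $\nabla f_\infty=f_\infty(1-f_\infty)(u-\beta v)$. Solving this ODE along the lines through a point where $0<f_\infty<1$ gives $f_\infty=M_p$. Since $f_\infty$ determines $p$, the whole sequence converges.
\end{proof}

Fix a smooth cutoff $\psi_0$ with $\one_{B_1}\le\psi_0\le\one_{B_2}$.

\begin{lem}\label{lem:stab}
Let $p_*=(\alpha_*,u_*,\beta_*)$ with $\beta_*>0$, and let $\cP\subset\{\beta>0\}$ be a closed ball around $p_*$. There is $c_*>0$ with the following property. If
\[
D(f)+\|\psi_0(f-M_{p_*})\|_{H^{-3/2}}^2\le c_*,
\]
then $\int_{B_1}g\ge c_*$, and there is $p\in\cP$ such that
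\begin{equation}\label{eq:stab}
\int_{B_\Lambda}\big|\sqrt f-\sqrt{M_p}\big|^2\dd v\lesssim\Lambda^8D(f)\qquad\text{for all }\Lambda\ge2 .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:compact}, taking $c_*$ small makes $f$ as close as we like to $M_{p_*}$ in $L^2(B_1)$. So Lemma \ref{lem:desv} applies on $B_1$ with uniform constants. By Lemma \ref{lem:compact} again, its parameters $(u,\beta)$ are as close as we like to $(u_*,\beta_*)$. Put $e=\xi-u+\beta v$.

Let $y$ be the truncation of $\eta-u\cdot v+\beta|v|^2/2$ to the interval $[\alpha_*-2,\alpha_*+2]$. Its average $\alpha$ over $B_1$ is close to $\alpha_*$, so $p=(\alpha,u,\beta)\in\cP$ and $|\alpha-\alpha_*|\le1$. At the points of $B_2$ where the truncation is inactive we have $g\gtrsim1$ and $\nabla y=e$. By the Poincar\'e inequality, $\|y-\alpha\|_{L^2(B_2)}^2\lesssim D$. Set
\[
\sigma=\arcsin\sqrt f,\qquad\sigma_p=\arcsin\sqrt{M_p}.
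\]
Then $|\sigma-\sigma_p|\lesssim|y-\alpha|$, because $|y-\alpha|\ge1$ wherever the truncation is active. Hence $\|\sigma-\sigma_p\|_{L^2(B_2)}^2\lesssim D$.

We now propagate this estimate along rays. With $\partial_\varrho$ the radial derivative,
\[
\partial_\varrho(\sigma-\sigma_p)=\tfrac14(\sin2\sigma-\sin2\sigma_p)\,\partial_\varrho\eta_p+\tfrac12\sqrt g\,e\cdot v/|v| .
\]
There is $\varrho_1$, depending only on $\cP$, such that $\partial_\varrho\eta_p\le0$ and $\sigma_p\le\pi/8$ for $\varrho\ge\varrho_1$. The function $\sin2\sigma$ increases on $[0,\pi/4]$. Therefore $m=\min(|\sigma-\sigma_p|,\pi/8)$ satisfies
\[
\partial_\varrho m\le C\one_{\varrho\le\varrho_1}m+\sqrt g|e| .
\]
Integrate from a radius $\varrho_0\in[1,2]$ and apply Cauchy-Schwarz. For $2\le\varrho\le\Lambda$ this gives
\[
m(\varrho)^2\lesssim m(\varrho_0)^2+\Lambda^5\int_1^\Lambda g|e|^2\varrho^{-4}\dd\varrho .
\]
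Average over $\varrho_0$ and integrate over $B_\Lambda\setminus B_2$. Since $|\sqrt f-\sqrt{M_p}|\le4m$, Lemma \ref{lem:desv} gives \eqref{eq:stab}.
\end{proof}

\section{Relaxation of the Bulk}\label{sec:bulk}

From now on $f$ is a regular solution. We first find a weak limit, without claiming that it has the right energy.

\begin{prop}\label{prop:weak}
There is $p_*$ with $\beta_*>0$ such that $\bar f(t)\rightharpoonup M_{p_*}$ weakly-$*$ as $t\to\infty$.
\end{prop}

\begin{proof}
Let $t_n\to\infty$. Put $\varepsilon_n=\frac1n+\int_{t_n}^\infty\!\int D$ and $I_n=[t_n,t_n+\varepsilon_n^{-1/2}]$. Conservation of mass bounds $\int_{\T^3}\int_{B_\Lambda}U$ uniformly in time. So \eqref{eq:flux} with $\chi=1$ gives
\begin{equation}\label{eq:Jsmall}
\int_{I_n}\|J\|_{L^1(\T^3\times B_\Lambda)}\le C_\Lambda\varepsilon_n^{1/4}\to0 .
\end{equation}
Apply Lemma \ref{lem:avg} with $K=r=1$, and let $n\to\infty$ and then $\delta\to0$. For every cutoff $\psi$, the average of $\|\psi f\|_{1,1}^2$ over $I_n$ tends to zero. So does the average of $\int D\dd x$.

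By a diagonal argument we find, along a subsequence, times $t_n'\in I_n$ and a function $f_\infty(v)$ with the following properties. We have $\bar f(t_n')\rightharpoonup f_\infty$, and for almost every $x$,
\[
f(t_n',x,\cdot)\rightharpoonup f_\infty,\qquad D(t_n',x)\to0 .
\]
By Lemma \ref{lem:compact} and dominated convergence, $f(t_n')\to f_\infty$ in $L^2_{\rm loc}(\T^3\times\R^3)$. The energy bound and \eqref{eq:logs} control the tails of the mass, the momentum and the entropy. So $f_\infty$ has the mass and momentum of $f$, and
\[
\int s(f_\infty)\dd v=\lim_{t\to\infty}\iint s(f(t))<0 .
\]
Hence $f_\infty(1-f_\infty)\not\equiv0$, and Lemma \ref{lem:compact} gives $f_\infty=M_p$. Integrability forces $\beta>0$. By \eqref{eq:Jsmall}, $\bar f(t_n)$ has the same weak limit.

It remains to see that the limit is unique. Suppose that $M_p$ and $M_{p'}$ have the same mass, momentum and entropy. The relative entropy of $M_p$ with respect to $M_{p'}$ is then $\frac{\beta'}2\int|v|^2(M_p-M_{p'})$. This is non-negative, and so is the expression with $p$ and $p'$ exchanged. Both therefore vanish, and $p=p'$.
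\end{proof}

Fix $\cP$ and $c_*$ as in Lemma \ref{lem:stab}. Choose $T_0\ge1$ such that $\|\psi_0(\bar f(t)-M_{p_*})\|^2_{H^{-3/2}}\le c_*/4$ for $t\ge T_0$. Define
\[
\Xi(t,x)=D(t,x)+\|\psi_0(f-\bar f)\|_{H^{-3/2}_v}^2 .
\]
Lemma \ref{lem:stab} applies to $f(t,x,\cdot)$ whenever $t\ge T_0$ and $\Xi(t,x)\le c_*/4$.

\begin{lem}\label{lem:global}
For each $t\ge T_0$ there is $p(t)\in\cP$ such that
\[
\int_{\T^3}\int_{B_\Lambda}\big|\sqrt f-\sqrt{M_{p(t)}}\big|^2\dd v\dd x\lesssim\Lambda^8\,\bar\Xi(t)\qquad\text{for all }\Lambda\ge2 .
\]
In particular, $\|\psi_0(f-\bar f)\|_{L^2_{x,v}}^2\lesssim\bar\Xi(t)$.
\end{lem}

\begin{proof}
There is nothing to prove if $\bar\Xi(t)\ge c_*/4$. Otherwise choose $x_0$ with $\Xi(t,x_0)\le\bar\Xi(t)$. Let $p(t,x)$ be the parameter given by Lemma \ref{lem:stab}, and set $p(t)=p(t,x_0)$. The map $p\mapsto\psi_0M_p\in H^{-3/2}$ is an injective immersion, so it is bi-Lipschitz on $\cP$. Comparing $f(t,x,\cdot)$ and $f(t,x_0,\cdot)$ through $\bar f(t)$, we get
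\[
|p(t,x)-p(t)|^2\lesssim\Xi(t,x)+\Xi(t,x_0)\qquad\text{whenever }\Xi(t,x)\le c_*/4 .
\]
At these points we use \eqref{eq:stab}. At the other points the inner integral is at most $C\Lambda^3\lesssim\Lambda^3\,\Xi(t,x)$.
\end{proof}

We now fix a large time $T$ and set
\[
I=[T_0,T],\qquad\Omega=I\times\T^3 .
\]
Let $L$ be a power of two comparable to $(\log T)^{4/\kappa}$. A particle is called fast if $|v|\ge L$. Throughout, $T$ is large enough that small powers of $1/L$ can be absorbed, and that $Te^{-L^{\kappa/2}/4}\le1$. Define the bad set and the error term by
\[
\cB=\{(t,x)\in\Omega:\Xi\ge L^{-10}\},\qquad\bE=L^{20}\Big(1+\int_\Omega\Xi\Big).
\]
By Lemma \ref{lem:stab},
\begin{equation}\label{eq:good}
\int_{B_1}g\dd v\ge c_*\qquad\text{and}\qquad\int_{B_L}f\Jap v\dd v\lesssim1\qquad\text{on }\Omega\setminus\cB .
\end{equation}
By Chebyshev's inequality, Lemma \ref{lem:global} and the Gaussian decay of $M_p$,
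\begin{equation}\label{eq:errors}
L^8|\cB|+L^3\int_\Omega\int_{L\le|v|\le64L}f\dd v\lesssim\bE .
\end{equation}
The influence of the fast particles on the bulk is measured by
\[
h(t,x)=\int_{|v|\ge L}f|v|^{\kappa-1}\dd v,\qquad\bN=\int_\Omega h .
\]

\begin{prop}\label{prop:bulk}
We have $\int_\Omega\Xi\lesssim L^2+\sqrt\bN$.
\end{prop}

\begin{proof}
On $B_2$ we have $U\lesssim L^2+h$, so \eqref{eq:flux} gives $|J|\lesssim\sqrt{d_1}\,(L+\sqrt h)$. Apply Lemma \ref{lem:avg} with $\psi=\psi_0$ and $K=r=1$. Recall that $\cM F=\cM(F-\bar F)$. We use \eqref{eq:Mbounds} with $q=2$ for the term containing $L$, and with $q=\infty$ for the term containing $\sqrt h$. Since $\int_\Omega D\lesssim1$, Lemma \ref{lem:global} gives
\[
\int_\Omega\Xi\le C+C\delta\int_\Omega\Xi+C_\delta\Big(L\Big(\int_\Omega\Xi\Big)^{1/2}+\sqrt\bN\Big).
\]
Fix $\delta$ small and apply Young's inequality.
\end{proof}

\section{Moment and Entropy Estimates for Fast Particles}\label{sec:fast}

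Let $\theta$ be smooth and non-decreasing, equal to $0$ on $[0,2]$ and to $1$ on $[4,\infty)$. From now on
\[
\chi(v)=\theta(|v|/L)\,|v|,
\]
so that $|\nabla\chi|\lesssim1$. Define
\[
\bW=\sup_I\iint f\Jap v^{2+\kappa},\qquad
\bD=\int_\Omega\int d_\chi\dd v,\qquad
\bY=\int_\Omega\int_{|v|\ge2L}f|v|^\kappa U\dd v,
\]
and put $\bZ=\bW+\bN+\bD+\bY$. Collisions between fast particles are measured by
\[
\bX=\int_\Omega\iint_{|v|,|w|\ge L}\frac{|v|^{4\kappa}}{|z|}\,ff_*\dd w\dd v .
\]
All these quantities are finite, because $f$ is regular.

For dyadic $R\ge L$, let $S_R=\{R\le|v|<2R\}$ and $\rho_R=\int_{S_R}f\dd v$. Let $\psi_R=\psi_1(v/R)$, where $\psi_1$ is a cutoff equal to $1$ on $\{1/2\le|v|\le3\}$ and supported in $\{1/4\le|v|\le4\}$.

\begin{prop}\label{prop:fast}
We have $\bZ\lesssim\bX+\bE$. Moreover, for $R\ge16L$,
\begin{equation}\label{eq:fisher}
\int_{\Omega\setminus\cB}\|\nabla(\psi_Rf)\|_{L^2_v}^2\lesssim R\,\bZ .
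\end{equation}
\end{prop}

\begin{proof}
\textbf{Step One: The Bad Set.} Since $|z|\le2\max(|v|,|w|)$, we have $\int_\Omega h^2\lesssim\bX$. By Cauchy-Schwarz and \eqref{eq:errors},
\begin{equation}\label{eq:bad}
L^4\int_\cB h\lesssim\bX+\bE .
\end{equation}
We always have $\int_{B_L}f\Jap v\lesssim L^4$. Together with \eqref{eq:good}, this gives
\begin{equation}\label{eq:cold}
\int_\Omega h\int_{B_L}f\Jap v\dd v\lesssim\bN+\bX+\bE .
\end{equation}
Splitting the integral that defines $U$ at $|w|=L$, we conclude that
\begin{equation}\label{eq:Y}
\bY\lesssim\bN+\bX+\bE .
\end{equation}

\textbf{Step Two: Cooling by the Bulk.} Let $\varphi=\theta(|v|/L)|v|^{2+\kappa}$. Integrating by parts,
\[
\frac{\mathrm d}{\mathrm dt}\iint f\varphi=\int_{\T^3}\iint\Big[fg_*\,\nabla\cdot(a\nabla\varphi)+gf_*\,\dv a\cdot\nabla\varphi\Big]\dd w\dd v\dd x .
\]
Only $|v|\ge2L$ contributes. On the region $|v|,|w|\ge L$, write the integrand as
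\[
fg_*\,a:\nabla^2\varphi+(fg_*+gf_*)\,\dv a\cdot\nabla\varphi .
\]
Since $\dv a$ is odd, we may replace $\nabla\varphi$ by $\frac12(\nabla\varphi-\nabla\varphi_*)$ in the second term. The integrand is then $O\big(ff_*(|v|+|w|)^\kappa/|z|\big)$, and this region contributes $O(\bX)$ after integration in time.

Now let $|w|<L$, so that $|z|\sim|v|$ and $z\cdot v\ge|v|^2/2$. Write $\nabla\varphi=\lambda(|v|)v$ with $\lambda\ge0$. Since $av=aw$, we have $a\nabla\varphi=\lambda\,aw$. Hence
\[
|\nabla\cdot(a\nabla\varphi)|\lesssim|w|\,|v|^{\kappa-2},\qquad\dv a\cdot\nabla\varphi\le-c|v|^{\kappa-1}\one_{|v|\ge4L}.
\]
The first term contributes at most $C/L$ times the left side of \eqref{eq:cold}. In the second term, $\int_{B_L}f_*\ge c_*$ outside $\cB$. The part $|v|\le4L$ of $\bW$ is $O(L^\kappa)$ by conservation of energy. We conclude that
\begin{equation}\label{eq:W}
\bW+\bC\lesssim L^{-1}\bN+\bX+\bE,\qquad\text{where}\quad\bC=\int_{\Omega\setminus\cB}\int_{|v|\ge4L}g|v|^{\kappa-1}\dd v .
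\end{equation}

\textbf{Step Three: The Weighted Entropy.} We have
\[
\frac{\mathrm d}{\mathrm dt}\iint\chi^2s(f)=-\iint\chi^2\xi\cdot J-2\iint\eta\,\nabla\chi\cdot\chi J .
\]
Symmetrizing in $v$ and $w$,
\[
\int\chi^2\xi\cdot J\dd v=\frac12\int d_\chi\dd v-\frac12\iint(\chi-\chi_*)^2\,\nabla f\cdot a\nabla f_*\dd w\dd v .
\]
In the last term we integrate by parts in both variables. As $\chi$ is Lipschitz and vanishes on $B_{2L}$, the result is $O(\int_{|v|\ge2L}fU\dd v)$. By \eqref{eq:flux},
\[
2|\eta\,\nabla\chi\cdot\chi J|\le\tfrac14d_\chi+Cg(\eta^2+|\eta|)U\one_{|v|\ge2L}.
\]
Integrate over $\Omega$, and use $s\le0$ and \eqref{eq:logs}. The exponential term in \eqref{eq:logs} contributes $O(Te^{-L^{\kappa/2}/4})=O(1)$. We obtain
\begin{equation}\label{eq:D}
\bD\lesssim\bW+\bY+1 .
\end{equation}

\textbf{Step Four: Saturated States.} Outside $\cB$, \eqref{eq:good} and \eqref{eq:poly} give $\int_{B_1}g_*|z\times e|^2\dd w\gtrsim|e|^2$ for all vectors $v$ and $e$. Keeping only $w\in B_1$ in the definition of $d_\chi$, we find
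\[
d_\chi\gtrsim|v|^{-1}g|\xi|^2\ge|v|^{-1}|\nabla f|^2\qquad\text{for }|v|\ge4L .
\]
Together with $\int_\Omega\int_{\supp\psi_R}f\lesssim R\bN$, this proves \eqref{eq:fisher}.

The term $\bC$ does not see the velocities where $f$ is close to $1$. For $R\ge16L$, let $V_R(t,x)$ be the measure of $\{v\in S_R:f>1/2\}$. We have $V_R\le2\rho_R$, and the Sobolev inequality gives $V_R^{1/3}\lesssim\|\nabla(\psi_Rf)\|_{L^2_v}^2$. Comparing $V_R$ with $R^{-3\kappa}$, we get
\[
V_R\lesssim R^{-2\kappa}\|\nabla(\psi_Rf)\|_{L^2_v}^2+R^{3\kappa}\rho_R^2 .
\]
Since $\sum_RR^{4\kappa-1}\int_\Omega\rho_R^2\lesssim\bX$, it follows from \eqref{eq:fisher} that
\[
\sum_{R\ge16L}R^{\kappa-1}\int_{\Omega\setminus\cB}V_R\lesssim L^{-\kappa}\bZ+\bX .
\]
Now $f\le2g+\one_{f>1/2}$. Using \eqref{eq:bad} on $\cB$ and \eqref{eq:errors} for $|v|\le16L$, we arrive at
\[
\bN\lesssim\bC+L^{-\kappa}\bZ+\bX+\bE .
\]
With \eqref{eq:Y}, \eqref{eq:W} and \eqref{eq:D}, this gives $\bZ\lesssim L^{-\kappa}\bZ+\bX+\bE$. The first term is absorbed.
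\end{proof}

\section{Collisions Between Fast Particles}\label{sec:core}

The following proposition is the main estimate of the paper. Its constant does not depend on the length of the time interval.

\begin{prop}\label{prop:core}
We have $\bX\lesssim L^{-\kappa}\bZ+\bE$.
\end{prop}

\begin{proof}
\textbf{Step One: Reduction to One Pair of Scales.} For dyadic $R\ge L$, let
\[
X_R=\int_\Omega\iint_{v\in S_R,\ |z|\le R/40}\frac{ff_*}{|z|} .
\]
Cutting $S_R$ into a bounded number of sets of diameter $R/40$ shows that $\int_\Omega\rho_R^2\lesssim RX_R$. If $v\in S_R$, $w\in S_{R'}$ and $|z|>R/40$, then $|z|\gtrsim\max(R,R')$. By Schur's test,
\[
\sum_{R,R'}\max(R,R')^{4\kappa-1}\rho_R\rho_{R'}\lesssim\sum_RR^{4\kappa-1}\rho_R^2 .
\]
Therefore $\bX\lesssim\sum_RR^{4\kappa}X_R$. The terms with $R<16L$ are $O(\bE)$, by $f\le1$ and \eqref{eq:errors}.

Fix $R\ge16L$, and let $F=\psi_Rf$ and $m(t)=\iint F$. By conservation of energy, the definition of $\bZ$ and \eqref{eq:flux},
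\begin{gather}
\sup_Im\lesssim R^{-2}\min(1,\bZ),\qquad\int_Im\dd t+\int_\Omega\Big(\int F\dd v\Big)^2\lesssim R\,\bZ,\label{eq:mass}\\
\int_\Omega\int_{\supp\psi_R}|J|\dd v\lesssim R^{-1}\bZ .\label{eq:J}
\end{gather}
Since $f\le1$, the pairs with $|z|\le2R^{-3/5}$ contribute at most $CR^{-6/5}\int_Im\lesssim R^{-1/5}\bZ$ to $X_R$. The other pairs are covered by $O(\log R)$ regions $r\le|z|\le2r$, with $R^{-3/5}\le r\le R/40$. We will prove that
\begin{equation}\label{eq:goal}
X_{R,r}:=\frac1r\int_\Omega\iint_{v\in S_R,\ r\le|z|\le2r}ff_*\lesssim R^{-1/100}(\bZ+|\cB|).
\end{equation}
Summing over $r$ and $R$ then gives the proposition, since $5\kappa<1/100$. We use the parameters
\[
\varepsilon=\frac1{50},\qquad\bar r=\max(r,R^{1/4}),\qquad\delta=\frac{R^{-1/2-\varepsilon}}{\bar r},\qquad K=\bar r^2R^{-1/2+2\varepsilon},\qquad\tau=\frac R{\sqrt K}.
\]
Note that $K\ge1$ and $\delta\le R^{-3/4}\le r$.

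\textbf{Step Two: Fine Spatial Scales.} We claim that
\begin{equation}\label{eq:fine}
r^2\int_I\|F\|_{K,r}^2\lesssim R^{-\varepsilon}(\bZ+|\cB|).
\end{equation}
The projection $\Pi_\delta$ acts only on $v$, so we may treat the points of $\cB$ and of its complement separately. By \eqref{eq:fisher}, \eqref{eq:mass} and $F^2\le F$,
\[
\int_I\|\Pi_\delta F\|_{L^2}^2\le\delta^2\int_{\Omega\setminus\cB}\|\nabla F\|_{L^2_v}^2+\int_\cB\int F\dd v\lesssim\delta^2R\,\bZ+\sqrt{|\cB|R\,\bZ}\lesssim R^{1/2}(\bZ+|\cB|).
\]
Lemma \ref{lem:avg} with $q=\infty$ in \eqref{eq:Mbounds}, together with \eqref{eq:mass} and \eqref{eq:J}, bounds the left side of \eqref{eq:fine} by a constant times
\[
r\delta R^{1/2}(\bZ+|\cB|)+\frac r{K\delta R}\,\bZ+\frac{r\log R}{KR^2}\,\bZ .
\]
The first two coefficients are at most $R^{-\varepsilon}$, and $r/K\le R^{1/4}$. This proves \eqref{eq:fine}.

\textbf{Step Three: The Density Met Along a Line.} Let $\mu_K$ be the periodization of $cK^3e^{-\Jap{Kx}}$, normalized to have mass one. Then
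\begin{equation}\label{eq:mu}
|\nabla_x\mu_K|\le K\mu_K,\qquad\mu_K(x)\lesssim K^3e^{-K\operatorname{dist}(x,\mathbb Z^3)},\qquad|1-\hat\mu_K(k)|^2\lesssim\frac{|k|^2}{K^2+|k|^2}.
\end{equation}
Let $\tilde\rho=\mu_K*_x\int F\dd v$. Divide $I$ into consecutive intervals $[t_j,t_{j+1})$ of length $\tau$, the last one possibly shorter. On each of them define
\[
\Gamma(t,x,v)=\frac1r\int_0^{t_{j+1}-t}\tilde\rho(t+\sigma,x+\sigma v)\dd\sigma .
\]
By \eqref{eq:mu},
\begin{equation}\label{eq:Gamma}
(\partial_t+v\cdot\nabla_x)\Gamma=-\tilde\rho/r,\qquad|\nabla\Gamma|\le K\tau\,\Gamma .
\end{equation}

We estimate the average of $\Gamma$ over a sphere of velocities. A sphere of radius $\ell$ in $\R^3$ meets $O(1+\ell^2)$ unit cells. So the part of it within distance $d$ of $\mathbb Z^3$ has area $O(d^2(1+\ell^2))$. By \eqref{eq:mu}, the average of $\mu_K$ over such a sphere is at most $C\min(K^3,K\ell^{-2}+K)$. Recall that $m\lesssim R^{-2}$. Hence, over any sphere of velocities with radius between $r/2$ and $8r$, the average of $\Gamma(t,x,\cdot)$ is at most
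\[
\frac C{rR^2}\int_0^\tau\min\big(K^3,K(\sigma r)^{-2}+K\big)\dd\sigma\le\Gamma_1:=\frac{C'}{R^2}\Big(\frac{K^2}{r^2}+\frac{K\tau}r\Big).
\]
Set
\[
\Gamma_0=R^{1/10}\Gamma_1,\qquad\Sigma(t,x)=\{v:\Gamma(t,x,v)\ge\Gamma_0\}.
\]
By Chebyshev's inequality, $\Sigma$ occupies a fraction at most $R^{-1/10}$ of each such sphere. We also record that
\begin{equation}\label{eq:G0}
\Gamma_0\sqrt K\lesssim R^{1/10}\Big(\frac{K^{5/2}}{r^2R^2}+\frac K{rR}\Big)\lesssim R^{1/10-1/4+5\varepsilon}=R^{-1/20}.
\end{equation}
Indeed, for $r\ge R^{1/4}$ the bracket is $r^3R^{-13/4+5\varepsilon}+rR^{-3/2+2\varepsilon}$. For $r\le R^{1/4}$ it is at most $R^{-4/5+5\varepsilon}+R^{-2/5+2\varepsilon}$.

\textbf{Step Four: Pairs with a Velocity Outside $\Sigma$.} The function $\Psi=\min(\Gamma,\Gamma_0)$ is Lipschitz and vanishes at $t_{j+1}$. By \eqref{eq:Gamma}, $|\nabla\Psi|\le K\tau\Gamma_0$ and
\[
\frac{\mathrm d}{\mathrm dt}\iint F\Psi=-\iint F\,\frac{\tilde\rho}r\,\one_{\Sigma^c}-\iint J\cdot\nabla(\psi_R\Psi).
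\]
We integrate over each interval and sum. By \eqref{eq:J} we have $\int_I|m'|\lesssim R^{-2}\bZ$, so
\[
\sum_jm(t_j)\le\frac1\tau\int_Im+\int_I|m'|+\sup_Im\lesssim\Big(\frac R\tau+R^{-2}\Big)\bZ .
\]
Using \eqref{eq:J} again and then \eqref{eq:G0},
\begin{equation}\label{eq:coarse}
\int_\Omega\int F\,\frac{\tilde\rho}r\,\one_{\Sigma^c}\dd v\lesssim\Gamma_0\Big(\frac R\tau+\frac{K\tau}R+R^{-2}\Big)\bZ\lesssim R^{-1/20}\bZ .
\end{equation}

Let $\phi$ be the Gaussian of unit mass and variance $r^2$ in $v$. The pairs in $X_{R,r}$ with at least one velocity outside $\Sigma$ contribute at most
\[
Cr^2\int_\Omega\int F\one_{\Sigma^c}\,(\phi*\phi*F)\dd v .
\]
In the last factor write $F=\mu_K*_xF+G$. Since $r^2\,\phi*\phi*(\mu_K*_xF)\lesssim\tilde\rho/r$, the first part is controlled by \eqref{eq:coarse}. For the second part, use $|\phi*\phi*G|\le\phi*|\phi*G|$ to bound it by
\[
C\Big(r^2\int_I\|\phi*F\|_{L^2}^2\Big)^{1/2}\Big(r^2\int_I\|\phi*G\|_{L^2}^2\Big)^{1/2}.
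\]
The first factor is $O(\sqrt\bZ)$, because $r^2(\phi*\phi)(z)\lesssim1/|z|$. By \eqref{eq:mu} we have $\|\phi*G\|_{L^2}\lesssim\|F\|_{K,r}$, so the second factor is controlled by \eqref{eq:fine}. Altogether, these pairs contribute $O(R^{-1/100}(\bZ+|\cB|))$.

\textbf{Step Five: Pairs with Both Velocities in $\Sigma$.} Fix $(t,x)$. Let $\{v_i\}$ be a maximal $r$-separated subset of $S_R$. The balls $b_i=B_{5r}(v_i)$ have bounded overlap and lie in $\{R/2\le|v|\le3R\}$. Every pair in $X_{R,r}$ lies in some $B_{3r}(v_i)$. Let $\psi$ be a cutoff at scale $r$, equal to $1$ on $B_{3r}(v_i)$ and supported in $B_{4r}(v_i)$. Put $m_i=\int_{b_i}f$.

Apply Lemma \ref{lem:BV} with $\psi'=\psi$ and the weight $\chi/R$. It gives a center $w_i\in\supp\psi$ such that
\[
\Phi_i:=\int\psi\,|(v-w_i)\times\nabla f|\dd v\qquad\text{satisfies}\qquad\Phi_i^2\lesssim\frac{r^3}{R^2}\int_{b_i}d_\chi\dd v+m_i^2 .
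\]
Let $A$ be a sphere centered at $w_i$ with radius in $[r/2,8r]$. Cauchy-Schwarz, the conclusion of Step Three and the embedding $W^{1,1}(\mathbb S^2)\subset L^2(\mathbb S^2)$ give
\[
\int_A\psi f\one_\Sigma\lesssim R^{-1/20}\int_A\big(|(v-w_i)\times\nabla(\psi f)|+\psi f\big).
\]
Integrating over the radius,
\[
\int_{r/2\le|v-w_i|\le8r}\psi f\one_\Sigma\dd v\lesssim R^{-1/20}(\Phi_i+m_i).
\]
If two points of $B_{3r}(v_i)$ are at distance at least $r$, then one of them lies in this annulus. So the pairs in $B_{3r}(v_i)\cap\Sigma$ contribute at most
\[
\frac CrR^{-1/20}m_i(\Phi_i+m_i)\lesssim R^{-1/20}\Big(\int_{b_i}d_\chi\dd v+\iint_{b_i\times b_i}\frac{ff_*}{|z|}\Big),
\]
where we used $r\le R$. Summing over $i$ and integrating over $\Omega$ gives $O(R^{-1/20}(\bD+\bY))$. This completes the proof of \eqref{eq:goal}.
\end{proof}

\section{Concluding the Convergence Theorems}\label{sec:end}

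\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:fast} and \ref{prop:core} give $\bZ\lesssim L^{-\kappa}\bZ+\bE$. Hence $\bZ\lesssim\bE$ when $T$ is large. By Proposition \ref{prop:bulk},
\[
\int_\Omega\Xi\lesssim L^2+\sqrt\bE\lesssim L^{10}\Big(1+\int_\Omega\Xi\Big)^{1/2}.
\]
We conclude that
\begin{equation}\label{eq:closed}
\int_\Omega\Xi\lesssim L^{20},\qquad\bW+\bN\lesssim L^{40}.
\end{equation}

Let $E(t)=\iint_{|v|\ge L}f|v|^2$. Splitting at $|v|=T^{1/3}$,
\begin{equation}\label{eq:tail}
\int_IE\dd t\le T^{(3-\kappa)/3}\bN+T^{1-\kappa/3}\bW\lesssim L^{40}T^{1-\kappa/3}.
\end{equation}
By Lemma \ref{lem:global}, for $t\in I$,
\[
\Delta(t):=\iint\Jap v^2\big|\sqrt f-\sqrt{M_{p(t)}}\big|^2\lesssim L^{10}\,\bar\Xi(t)+E(t)+e^{-cL^2}.
\]
By Cauchy-Schwarz, the mass, momentum and energy of $M_{p(t)}$ differ by $O(\sqrt\Delta)$ from those of $f$, which are those of $M$. Up to constant factors, the map from $p$ to these moments is the gradient of the function $\int\log(1+e^{\eta_p})\dd v$, whose Hessian is positive definite. This map is therefore bi-Lipschitz on compact subsets of $\{\beta>0\}$. So the parameter of $M$ is within $O(\sqrt\Delta)$ of $p(t)$, and
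\[
\iint\Jap v^2|\sqrt f-\sqrt M|^2\lesssim\Delta .
\]
Since $0\le f\le1$ and $\sup M<1$, we have the elementary inequalities
\begin{gather*}
f\log\frac fM-f+M\lesssim\Big(1+\log\frac1M\Big)|\sqrt f-\sqrt M|^2,\\
(1-f)\log\frac{1-f}{1-M}+f-M\lesssim|f-M|^2 .
\end{gather*}
Thus
\[
\cH(t)\lesssim L^{10}\,\bar\Xi(t)+E(t)+e^{-cL^2}.
\]
Integrate over $I$. By the monotonicity of $\cH$, \eqref{eq:closed} and \eqref{eq:tail},
\[
(T-T_0)\,\cH(T)\lesssim L^{40}T^{1-\kappa/3}.
\]
As $L$ is a power of $\log T$, this proves that $\cH(T)\lesssim T^{-\kappa/4}$.

The Csisz\'ar-Kullback-Pinsker inequality now gives $\|f(T)-M\|_{L^1}\lesssim T^{-\kappa/8}$. We interpolate with the bound on $\bW$ in \eqref{eq:closed}. The exponent of the $L^1$ norm is $\kappa/(4+2\kappa)>\kappa/5$, which gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
The Landau-Coulomb equation on $\T^3$ is invariant under $f\mapsto\lambda f(\lambda t,x,v/\lambda)$. We may therefore assume that $f\le1/2$. We repeat the proof with
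\[
g=f,\qquad s(f)=f\log f-f,\qquad\eta=\log f,\qquad M_p=e^{\eta_p}.
\]
The relations $\nabla f=g\xi$, $0<g\le f\le1$ and $s\le0$ still hold, and so do \eqref{eq:H} and \eqref{eq:logs}. Only the following points change.

In Lemma \ref{lem:compact}, the limiting ODE is $\nabla f_\infty=f_\infty(u-\beta v)$. In Proposition \ref{prop:weak}, $g_\infty\not\equiv0$ follows from the conservation of mass. In Lemma \ref{lem:stab} we take $\sigma=\sqrt f$ and $\sigma_p=\sqrt{M_p}$. Then
\[
\partial_\varrho(\sigma-\sigma_p)=\tfrac12(\sigma-\sigma_p)\,\partial_\varrho\eta_p+\tfrac12\sqrt g\,e\cdot v/|v|,
\]
and we use $m=|\sigma-\sigma_p|$. In Proposition \ref{prop:fast} we have $V_R=0$. In the last part of the proof, the convex function is $\int e^{\eta_p}\dd v$, and only the first elementary inequality is needed, with $|\log M|$ in place of $\log(1/M)$.
\end{proof}

\end{document}
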